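\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}

\title{The Graham--H\"aggkvist conjecture holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graham and H\"aggkvist conjectured that every tree $T$ with $t$ edges decomposes every $2t$-regular graph and every $t$-regular bipartite graph. We prove this asymptotically, for all trees and for hosts of any order. Copies of $T$ decompose all but an $o(1)$ fraction of the edges of any $2t$-regular graph, and of any regular bipartite graph of degree $(1+o(1))t$.

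If $T$ has maximum degree at most $t^{1-\delta}$, then degree $(1+o(1))t$ suffices in all regular graphs. This extends a theorem of Montgomery, M\"uyesser, Pokrovskiy and Sudakov on paths.
\end{abstract}

\section{Introduction}

The Erd\H os--S\'os conjecture asserts that average degree greater than $t-1$ forces every tree with $t$ edges. Kalai extended it to tight trees in uniform hypergraphs, and Stein~\cite{Stein} proved this extension for $r$-partite hosts. In 2026 both conjectures were settled in full, by arguments found by GPT-6 Astra; see~\cite{AB,RS,Fre} for graphs and~\cite{MV} for hypergraphs.

So we know which degree forces one copy of a tree. It is natural to ask next when the whole host can be split into such copies. We say that $T$ \emph{decomposes} $G$ if $E(G)$ can be partitioned into copies of $T$. The central conjecture is the following.

\begin{conjecture}[Graham and H\"aggkvist, see~\cite{Hag}]\label{GH}
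Every tree with $t$ edges decomposes every $2t$-regular graph and every $t$-regular bipartite graph.
\end{conjecture}

The conjecture asks for $n$ edge-disjoint copies, where $n$ is the order of the host in the first case and the size of one partition class in the second. Repeated use of the Erd\H os--S\'os theorem gives about $n/2$ copies in the first case, and only about $n/t$ in the second.

The known results restrict the host or the tree. H\"aggkvist~\cite{Hag} treated hosts whose girth is large compared with the diameter of the tree. The case of $K_{2t+1}$ is Ringel's conjecture. It was proved for large $t$ by Montgomery, Pokrovskiy and Sudakov~\cite{MPS}, and by Keevash and Staden~\cite{KS}, who allow dense quasirandom hosts. Further packing results for dense hosts can be found in~\cite{ABCHPT,CKKO,FNSS}. The closest result for arbitrary regular hosts is due to Montgomery, M\"uyesser, Pokrovskiy and Sudakov~\cite{MMPS}. They showed that almost all edges of a $d$-regular graph can be decomposed into paths of length about $d$, an approximate solution to a problem of Kotzig.

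Our main result is an asymptotic form of both parts of Conjecture~\ref{GH}. It makes no assumption on the shape of the tree, or on the order or expansion of the host.

\begin{theorem}\label{main}
For every $\eps>0$ there is $t_0$ such that the following holds for every tree $T$ with $t\ge t_0$ edges.
\begin{enumerate}
\item[(a)] Every $2t$-regular graph on $n$ vertices contains at least $(1-\eps)n$ edge-disjoint copies of $T$.
\item[(b)] Every regular bipartite graph of degree at least $(1+\eps)t$, with $n$ vertices in each class, contains at least $(1-\eps)n$ edge-disjoint copies of $T$.
\end{enumerate}
\end{theorem}

Stars show that the factor $2$ in (a) cannot be lowered (Proposition~\ref{stars}). It is only needed, however, for trees with vertices of very high degree. Our second result extends the path theorem of~\cite{MMPS} to all other trees.

\begin{theorem}\label{light}
For all $\eps,\delta>0$ there is $t_0$ such that the following holds. Let $T$ be a tree with $t\ge t_0$ edges and maximum degree at most $t^{1-\delta}$, and let $G$ be a regular graph of degree at least $(1+\eps)t$. Then edge-disjoint copies of $T$ cover all but at most $\eps|E(G)|$ edges of $G$.
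\end{theorem}

We remove copies of $T$ at random, one at a time. The difficulty is that each copy has to use all remaining edges with nearly the same probability. In a random greedy embedding every step has a small bias, and in a poorly expanding host these biases can add up along a long path of $T$. We avoid this by giving each host vertex its own clock, which runs only while the embedding is being extended from one of its neighbours. The resulting random embedding has an explicit density, which can be read in either direction along a path. As a result the bias does not grow with the length of the path (Lemma~\ref{reverse}).

The use of a random order together with a reversal comes from the proof of the Erd\H os--S\'os theorem~\cite{AB,RS,Fre}. That proof has, in effect, one clock for all vertices. Separate clocks let us embed trees that are much larger than the degree of the remaining graph. They resemble the soft local times of Popov and Teixeira~\cite{PT}. We also use the equalising deletions familiar from the semi-random method~\cite{MR}.

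In Section~\ref{sec:deduce} we state our packing lemma, Lemma~\ref{pack}, and derive both theorems from it. Section~\ref{sec:clocks} introduces the clocks, and Section~\ref{sec:pack} proves Lemma~\ref{pack}. In Section~\ref{sec:limits} we discuss sharpness and what remains open.

\section{Proof of Theorems~\ref{main} and~\ref{light}}\label{sec:deduce}

All trees are rooted. Given $d$ and $0<c\le 1/100$, a \emph{hub set} of $T$ is a set $K\subseteq V(T)$ with the following properties. It contains the root, it is closed under taking lowest common ancestors, $|K|\le 20d^c$, and every vertex outside $K$ has at most $d^{1-c}$ children and at most $d^{1-c}$ grandchildren. The vertices of $K$ are \emph{hubs}. A \emph{spoke} is a child of a hub that is not itself a hub.

\begin{fact}\label{hubs}
Every tree with $t\ge1$ edges has a set of at most $10t^c$ vertices that is a hub set for every $d\ge t/2$.
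\end{fact}

\begin{proof}
Take the root and all vertices with more than $t^{1-c}/2$ children or more than $t^{1-c}/2$ grandchildren. These are at most $5t^c$ vertices, and closing under lowest common ancestors at most doubles their number.
\end{proof}

To treat bipartite and general hosts together, we consider a bipartite graph $H$ with sides $V_0,V_1$, and a map $\pi$ on $V(H)$ that is injective on each side. A copy of $T$ in $H$ is \emph{proper} if its root lies in $V_0$ and $\pi$ is injective on its vertices.

\begin{lemma}\label{pack}
For all $0<\eps<1$ and $0<c\le1/100$ there is $d_0$ such that the following holds for all real $d\ge d_0$ and $\rho\in[1/2,1]$. Let $H$ and $\pi$ be as above. Suppose that all degrees in $H$ are $(1\pm d^{-1/3})d$, and that any two vertices have at most $(1+d^{-1/3})\rho d$ common neighbours. Let $T$ be a tree with $t$ edges and a hub set with $a$ spokes, such that
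\[
a+\rho(t-a)\le(1-\eps)d.
\]
Then $H$ contains at least $(1-\eps)\rho|V_0|$ edge-disjoint proper copies of $T$, and each hub has distinct images in distinct copies.
\end{lemma}

We apply the lemma to a general graph through the next fact.

\begin{fact}\label{orient}
Let $d$ be large, and let $G$ be a graph with all degrees $2d\pm d^{3/5}$. Then there are $H$ and $\pi$ with $|V_0|=|V(G)|$ that satisfy the assumptions of Lemma~\ref{pack} for every $\rho\ge1/2$, and such that $\pi$ maps edge-disjoint proper copies in $H$ to edge-disjoint copies in $G$.
\end{fact}

\begin{proof}
Orient the edges of $G$ at random. By Chernoff's inequality and the local lemma, we can achieve that all in- and out-degrees are $(1\pm d^{-1/3})d$, and that any two vertices have at most $(1+d^{-1/3})d/2$ common in-neighbours and at most this many common out-neighbours. Put $V_i=V(G)\times\{i\}$, join $(x,0)$ to $(y,1)$ for each arc $x\to y$, and let $\pi(x,i)=x$.
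\end{proof}

We also need Galvin's theorem~\cite{Gal}: a bipartite multigraph of maximum degree at most $m$ has a proper edge-colouring from any lists of size at least $m$.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume $\eps<1$, and put $\xi=\eps/10$ and $c=1/100$. Take the hub set from Fact~\ref{hubs}, and let $a$ be the number of spokes. Part (b) is Lemma~\ref{pack} with $\pi$ the identity, $\rho=1$ and $\xi$ in place of $\eps$.

For (a), let $G$ be $2t$-regular. Suppose first that $t-a\ge\xi t$. With $d=t$ and $\rho=1-\xi$ we have $a+\rho(t-a)\le(1-\xi^2)d$. So Fact~\ref{orient} and Lemma~\ref{pack} give $(1-\xi^2)(1-\xi)n$ copies.

Now suppose that $t-a<\xi t$. No child of a spoke is a spoke, so at least $(1-2\xi)t$ spokes are leaves. Delete $m=\lceil3\xi t\rceil$ of them to obtain $T'$, keeping the same hubs. By Chernoff's inequality and the local lemma, there is a set $Z\subseteq V(G)$ in which every vertex has $4\xi t\pm t^{0.55}$ neighbours. Double counting gives $|Z|\le3\xi n$. Put $d=(1-2\xi)t$, so that $T'$ has at most $(1-\xi)d$ edges. Fact~\ref{orient} and Lemma~\ref{pack}, with $\rho=1$, give at least $(1-\xi)(1-3\xi)n$ edge-disjoint copies of $T'$ in $G-Z$, in which each hub has distinct images.

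Form a bipartite multigraph between these copies and $V(G)\setminus Z$. For each copy and each deleted leaf, add an edge from the copy to the image $x$ of the parent of the leaf, with list $N_G(x)\cap Z$. As each hub has distinct images, the maximum degree is at most $m$. Colour the edges by Galvin's theorem, and embed each leaf at its colour. The colours at a copy are distinct, so we obtain copies of $T$. The colours at each $x$ are distinct, so these copies are edge-disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{light}]
Assume $\eps<1$, and put $\xi=\eps/10$, $c=\min\{\delta/2,1/100\}$ and $m=\lceil(1+\xi)t\rceil$. The hub set from Fact~\ref{hubs} has $a\le10t^{1+c-\delta}=o(t)$ spokes. Take an edge-colouring of $G$ given by Vizing's theorem, in which every vertex misses exactly one colour. Split the colours into sets of sizes between $m$ and $2m-1$. A set of $2d$ colours spans a subgraph $G'$ with all degrees $2d$ or $2d-1$.

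Put $\rho=\min\{1,d/((1+\xi)t)\}$. Then $\rho\ge1/2$, and for large $t$ we have $a+\rho(t-a)\le(1-\xi/2)d$ and $\rho t\ge(1-\xi)d$. By Fact~\ref{orient} and Lemma~\ref{pack}, edge-disjoint copies of $T$ cover at least $(1-\xi/2)\rho t|V(G)|\ge(1-2\xi)|E(G')|$ edges of $G'$. Summing over the sets of colours proves the theorem.
\end{proof}

\section{Clocks}\label{sec:clocks}

From now on $\gamma\in(0,1/10)$ and $c$ are fixed, and asymptotic notation refers to $d\to\infty$. A quantity is \emph{negligible} if it is at most $\exp(-d^{\alpha})$, where $\alpha>0$ depends only on $\gamma$ and $c$.

Let $U$ be a finite set. Each $z\in U$ has a \emph{threshold} $\theta_z$, chosen independently and uniformly from $[0,1]$, and an \emph{exposure} $e_z$, which is initially $0$. At the start, at most two elements may be declared \emph{used}.

A \emph{step} with candidate set $C\subseteq U$ raises the exposures of all elements of $C$, used or not, at unit speed. It ends when $e_z=\theta_z$ for some unused $z\in C$. The step \emph{returns} this element, which then becomes used. A \emph{run} consists of at most $2d$ steps with candidate sets of size at most $2d$. Each candidate set may depend on the history and on independent randomness. The run \emph{overflows}, and stops, if some exposure reaches $1-\gamma$.

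\begin{lemma}\label{density}
Suppose that each candidate set is determined by the elements returned earlier. Let $z_1,\dots,z_m$ be distinct and initially unused, with $z_i$ in the corresponding candidate set $C_i$. For $s\in(0,\infty)^m$, put $e_z=\sum_{i:z\in C_i}s_i$. On the set of $s$ with all $e_z<1-\gamma$, the outcome that step $i$ lasts $s_i$ and returns $z_i$, for all $i$, has density
\[
\prod_{z\text{ unused at the end}}(1-e_z).
\]
\end{lemma}

\begin{proof}
This outcome occurs exactly if $\theta_{z_i}=\sum_{j\le i:\,z_i\in C_j}s_j$ for each $i$, and $\theta_z>e_z$ for each $z$ that is unused at the end. The equations form a triangular system with ones on the diagonal, and their values lie in $(0,1)$.
\end{proof}

Given the history, the thresholds of the unused elements are independent, and $\theta_z$ is uniform in $(e_z,1)$. So during a step, an element of a set $Y\subseteq C$ is returned at rate
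\[
r(Y):=\sum_{z\in Y\text{ unused}}\frac1{1-e_z}.
\]
We use this notation for all $Y\subseteq U$. The next lemma shows that these rates hardly change, even if most of $Y$ is used up.

\begin{lemma}\label{rates}
Let $\mathcal Y$ be a family of subsets of $U$ of size at most $2d$, with each element in at most $d^3$ of them. Except with negligible probability, $|r(Y)-|Y||<d^{2/3}$ for all $Y\in\mathcal Y$ throughout a run.
\end{lemma}

\begin{proof}
Fix $Y$, and let $Y'$ be the set of its initially unused elements. Until a candidate set meets $Y$, we have $r(Y)=|Y'|$. Condition on the history up to that moment. Then $B=|\{z\in Y':\theta_z>1-\gamma\}|$ is binomial with mean $\gamma|Y'|$.

Given the history at any later moment of the run, $B$ is a sum of independent Bernoulli variables with mean $\gamma r(Y)$. Consider the first moment at which $|r(Y)-|Y||\ge d^{2/3}$, if there is one. Given the history then, Chebyshev's inequality shows that $|B-\gamma|Y'||\ge\gamma d^{2/3}/2$ with probability at least $1/2$. By Chernoff's inequality, this deviation of $B$ has negligible probability. So it is also negligibly likely that such a moment occurs.

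In any run at most $4d^5$ members of $\mathcal Y$ meet a candidate set. Hence the probabilities of the events we conditioned on sum to at most $4d^5$, and the lemma follows.
\end{proof}

We now come to the key estimate. Let $J$ be a graph of maximum degree at most $2d$, let $S,W\subseteq V(J)$ be disjoint, and write $N_W(x)=N_J(x)\cap W$. Consider a path $x_0x_1\dots x_\ell$ in $J$ with $x_0\in S$ and $x_1,\dots,x_\ell\in W$. Let $P(x_0,\dots,x_\ell)$ be the probability that a run on $W$, with no element used initially and with candidate sets $N_W(x_0),\dots,N_W(x_{\ell-1})$, returns $x_1,\dots,x_\ell$ without overflowing.

\begin{lemma}\label{reverse}
Let $2\le\ell\le2d$, $A\subseteq W$ and $D_1,D_2\in[d^{9/10},2d]$. Suppose that every vertex of $S$ has at least $D_1$ neighbours in $W$, and that every vertex of $A$ has at least $D_2$ neighbours in $W$ and at most $D_0$ neighbours in $S$. Then for all $x,y\in W$,
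\[
\sum P(x_0,\dots,x_\ell)\le\big(1+O(d^{-1/5})\big)\frac{D_0}{D_1D_2},
\]
where the sum is over all paths as above with $x_1\in A$, $x_{\ell-1}=x$ and $x_\ell=y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{density}, $P(x_0,\dots,x_\ell)$ is the integral of $\prod(1-e_z)$ over those $s$ for which all $e_z<1-\gamma$. Here $e_z$ is the sum of the $s_i$ with $z\in N_W(x_{i-1})$, and the product is over $z\in W\setminus\{x_1,\dots,x_\ell\}$. Let $e'_z$ be the part of $e_z$ that comes from $s_3,\dots,s_\ell$.

Consider the \emph{reverse run}. It declares $x$ and $y$ used, starts with the candidate set $N_W(x)$, and makes $\ell-2$ steps, each time from the vertex just returned. By Lemma~\ref{density}, the same product with $e'_z$ in place of $e_z$ is the density with which the reverse run returns $x_{\ell-2},\dots,x_1$ in steps lasting $s_\ell,\dots,s_3$. Let $r'$ denote the rates at the end of this run. Since $1-e_z\le(1-e'_z)\exp(-(e_z-e'_z)/(1-e'_z))$, we have
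\[
\prod(1-e_z)\le\exp\big(-s_1r'(N_W(x_0))-s_2r'(N_W(x_1))\big)\prod(1-e'_z).
\]
Integrate over $s_1,s_2\in(0,1)$. The sum in the lemma is then at most the expectation, over completed reverse runs with $x_1\in A$, of
\[
\sum_{x_0\in N_J(x_1)\cap S}\min\Big\{1,\frac1{r'(N_W(x_0))\,r'(N_W(x_1))}\Big\}.
\]
This expression is always at most $D_0$. By Lemma~\ref{rates}, except with negligible probability it is at most $D_0/((D_1-d^{2/3})(D_2-d^{2/3}))$. The lemma follows.
\end{proof}

\section{Proof of Lemma~\ref{pack}}\label{sec:pack}

We use Freedman's inequality~\cite{Freed}. For a martingale with differences bounded by $L$, the probability that at some time it has moved by at least $u$, while its conditional variances sum to at most $v$, is at most $2\exp(-u^2/(2v+2Lu))$. In particular, consider an adapted sequence of variables in $[0,L]$. The probability that at some time their conditional means sum to at most $\mu$, while the variables sum to at least $\mu+u$, is at most
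\begin{equation}\label{tail}
2\exp\Big(-\frac{u^2}{2L(\mu+u)}\Big).
\end{equation}

Let $K$ be the hub set. Note that $t\le2d$, and put
\[
\gamma=\eps/10,\qquad h=|K|,\qquad \eta=d^{-2c},\qquad Q=\lceil d^{10c}\rceil,\qquad d'=(1-\gamma)d.
\]
The \emph{side} of a vertex of $T$ is $V_0$ if its depth is even, and $V_1$ otherwise.

\subsection{Preparing the tree and the host}

Call a vertex of $T$ \emph{ordinary} if it is neither a hub nor a spoke. Its parent is then not a hub. For each hub $k$ other than the root, the ordinary vertices between $k$ and the nearest hub above $k$ form a \emph{path group}. The path groups are disjoint, because $K$ is closed under lowest common ancestors. The remaining ordinary vertices form one more group, the \emph{bulk}. All children of a bulk vertex lie in the bulk.

Split each group into two \emph{types} according to side, and let the spokes of each hub form one further type. Types may be empty. A type $\sigma$ with $t_\sigma$ vertices gets the weight
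\[
\omega_\sigma=
\begin{cases}
t_\sigma/((1-2\gamma)d')+\gamma/h&\text{if $\sigma$ is a spoke type,}\\
\rho t_\sigma/((1-2\gamma)d')+\gamma/h&\text{if $\sigma$ belongs to a path group,}\\
\rho t_\sigma/((1-2\gamma)d')+\gamma&\text{if $\sigma$ belongs to the bulk.}
\end{cases}
\]
The weights sum to at most $(1-\eps)/(1-3\gamma)+5\gamma\le1$. For a group $g$, let $f_g$ be the sum of the weights of its two types.

Colour each pair of elements of $[Q]$ independently, with type $\sigma$ with probability $\omega_\sigma$, and otherwise with no type. By Chernoff's inequality, we can fix such a colouring $\chi$ with the following property.
\begin{enumerate}
\item[(C)] Let $j\le3$, let $b_1,\dots,b_j\in[Q]$ be distinct, and let each $A_i$ consist of one type or of the two types of a group. Then the number of $b$ with $\chi(b_ib)\in A_i$ for all $i$ is $(1\pm\eta)Q\prod_i\sum_{\sigma\in A_i}\omega_\sigma$.
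\end{enumerate}
Indeed, there are only polynomially many such counts, and each has mean $\Omega(d^{7c})$.

Next, give each element of $\pi(V(H))$ a uniformly random \emph{class} in $[Q]$, and let $\cl(x)$ be the class of $\pi(x)$. Make each edge of $H$ a \emph{$k$-link} with probability $\gamma/h$ for each hub $k$, and \emph{plain} with the remaining probability $1-\gamma$. By Chernoff's inequality and the local lemma, we can fix these choices so that the following holds.
\begin{enumerate}
\item[(H)] In each class, every vertex has $(1\pm\eta)d'/Q$ plain neighbours and $(1\pm\eta)\gamma d/(hQ)$ neighbours along $k$-links, for each $k$. Any two vertices have at most $\rho d'/Q$ common plain neighbours in each class.
\end{enumerate}

The \emph{pool} of a group $g$ consists of the plain edges $xy$ for which $\chi(\cl(x)\cl(y))$ is a type of $g$. A \emph{home} is a pair $(k,y)$, where $k$ is a hub and $y$ is a vertex on its side. Pool edges and homes are called \emph{resources}.

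We control the set of remaining resources by \emph{tests}. A test is a family of pairwise disjoint sets of resources, all of the same size $j\in\{1,2\}$. For each vertex $x$ and class $b$, the tests at $x$ are the following.
\begin{enumerate}
\item[(T1)] The pool edges from $x$ to class $b$, as singletons.
\item[(T2)] For each hub $k$, and each graph $F$ formed by the plain edges or by the links of one hub: the homes $(k,y)$ with $\cl(y)=b$ and $xy\in F$, as singletons.
\item[(T3)] For each $z\ne x$: the sets of pool edges on the plain paths $xwz$ with $\cl(w)=b$, provided that these sets are non-empty.
\end{enumerate}
There are at most $d^3$ non-empty tests at $x$, each with at most $2d/Q$ members. The tests (T2), and the tests (T1) for pools of path groups, are \emph{fine}. The others are \emph{coarse}.

Let $R$ be a set of resources and let $p\in[\gamma,1]$. For a test $\mathcal F$, let $Z$ be the number of its members contained in $R$. We say that $\mathcal F$ is \emph{passed} if
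\[
\begin{aligned}
|Z-p|\mathcal F||&\le d^{2/3}&&\text{for a fine test,}\\
|Z-p|\mathcal F||&\le d^{1-c/5}/Q&&\text{for a coarse test (T1),}\\
Z-p^j|\mathcal F|&\le d^{1-c/5}/Q&&\text{for a test (T3).}
\end{aligned}
\]
A vertex is \emph{good} if all tests at it are passed, and \emph{bad} otherwise.

\subsection{Embedding one copy}

Fix $R$, $p$ and a class $\beta$. Let $J_g$ be the graph of the edges of $R$ in the pool of $g$. For each vertex $v$ of $T$, we define a set $U_v$ of vertices on the side of $v$, and a number $\omega_v$.
\begin{itemize}
\item If $v$ is a hub, then $U_v$ consists of the vertices $y$ of class $\beta$ with $(v,y)\in R$, and $\omega_v=p/Q$.
\item If $v$ has type $\sigma$, then $U_v$ consists of the vertices $y$ with $\chi(\beta\cl(y))=\sigma$, and $\omega_v=\omega_\sigma$.
\end{itemize}
If $v$ is not the root, we also define a graph $G_v$ and a number $\delta_v$:
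\[
(G_v,\delta_v)=
\begin{cases}
(\text{the $v$-links},\ \gamma d/h)&\text{if $v$ is a hub,}\\
(\text{the plain edges},\ d')&\text{if $v$ is a spoke,}\\
(J_g,\ pf_gd')&\text{if $v$ lies in the group $g$.}
\end{cases}
\]
Put $C_v(x)=N_{G_v}(x)\cap U_v$ and $D_v=\delta_v\omega_v$. Then $D_v=\Omega(d^{1-11c})$ for hubs, $D_v=\Omega(d^{1-2c})$ for all other vertices, and $D_v=\Omega(d)$ in the bulk.

Let $u$ be the parent of $v$, and let $x\in U_u$ and $y\in U_v$ be good. Count the relevant classes by (C), and the neighbours in each class by (H), (T1) and (T2). This gives
\begin{equation}\label{deg}
|C_v(x)|=(1+O(\eta))\delta_v\omega_v,\qquad |N_{G_v}(y)\cap U_u|=(1+O(\eta))\delta_v\omega_u,
\end{equation}
except that $O(\eta)$ is replaced by $o(1)$ if $v$ lies in the bulk.

Suppose in addition that $v$ is not a hub, that $g$ is a group, and that $z$ is a vertex with $\cl(z)\notin\{\beta,\cl(x)\}$. Then
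\begin{equation}\label{codeg}
|C_v(x)\cap N_{J_g}(z)|\le(1+o(1))\rho pf_gD_v.
\end{equation}
Indeed, if $v$ is a spoke, then $\cl(x)=\beta$. By (C) there are $(1\pm\eta)Q\omega_vf_g$ relevant classes, and by (H) and (T3) each contributes at most $(1+o(1))\rho pd'/Q$. If $v$ lies in a group $g'$, then there are $(1\pm\eta)Q\omega_vf_{g'}f_g$ relevant classes, each contributing at most $(1+o(1))\rho p^2d'/Q$.

A \emph{start} is a good vertex $x_*$ such that $(\text{root},x_*)\in R$. The \emph{attempt} from $x_*$ takes $\beta=\cl(x_*)$ and builds a map $\varphi$ as follows. Put clocks on the union $U$ of the sets $U_v$ over all non-hubs $v$, with no vertex used. Map the root to $x_*$, and treat the other vertices in a fixed order in which parents precede their children. Suppose that the parent of $v$ has been mapped to $x$. If $v$ is a hub, choose $\varphi(v)$ uniformly from $C_v(x)$. Otherwise, let $\varphi(v)$ be returned by a step with candidate set $C_v(x)$.

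Let $\mathcal Y$ consist of the sets $C_v(x)$ for non-hubs $v$, their intersections with single classes, and the sets $C_v(x)\cap N_{J_g}(z)$. Each vertex of $U$ lies in at most $d^3$ of these sets. Put $M=d^{1-c/2}/Q$. We abort the attempt as soon as one of the following happens.
\begin{enumerate}
\item[(A1)] A vertex is mapped to a bad vertex.
\item[(A2)] The images of two hubs have the same value under $\pi$.
\item[(A3)] $|r(Y)-|Y||\ge d^{2/3}$ for some $Y\in\mathcal Y$.
\item[(A4)] More than $M$ bulk children of one vertex are mapped to one class.
\item[(A5)] The run overflows.
\end{enumerate}
Otherwise the attempt \emph{succeeds}. In that case $\varphi$ gives a proper copy of $T$, because distinct types use disjoint sets of classes other than $\beta$, and each type lies on one side.

Consider the step for a non-hub $v$, and condition on the history before it. By (A3) and~\eqref{deg}, the total rate during the step is $(1+o(1))D_v$. This has three consequences.
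\begin{enumerate}
\item[(P1)] The step lasts longer than $s$ with probability at most $\exp(-(1-o(1))D_vs)$.
\item[(P2)] If $Y\in\mathcal Y$ is a subset of the candidate set, then the step returns a vertex of $Y$ with probability at most $(1+o(1))(|Y|+d^{2/3})/D_v$. In particular, it returns a vertex of a given class with probability $O(d/(QD_v))$.
\item[(P3)] The step returns a given vertex with probability $O(1/D_v)$.
\end{enumerate}

\begin{claim}\label{success}
Each attempt is aborted by one of (A2)--(A5) with probability $o(1)$.
\end{claim}

\begin{proof}
Rule (A2) applies with probability $O(h^2/d^{1-11c})=o(1)$, and Lemma~\ref{rates} deals with (A3). A vertex has at most $d^{1-c}$ bulk children, and by (P2) each lands in a given class with conditional probability $O(1/Q)$. So by~\eqref{tail}, rule (A4) applies with negligible probability.

We turn to (A5). Fix a non-empty type $\sigma$, and let $U_\sigma$ and $D$ be the common values of $U_v$ and $D_v$ for $v\in\sigma$. We first show that, except with negligible probability, each $z\in U_\sigma$ lies in the candidate sets of at most $(1-2\gamma+o(1))D$ steps. For a spoke type this is clear, since $t_\sigma\le(1-2\gamma)D$.

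So let $\sigma$ belong to a group $g$. Then $\rho pf_gt_\sigma\le(1-2\gamma)D$, and in particular $t_\sigma=O(d^cD)$. A non-hub has $O(d^{-c}D)$ children and grandchildren in $\sigma$, as it has at most one of each in a path group, and at most $d^{1-c}$ of each in the bulk.

For a class $b$, let $n_b$ count the vertices of $\sigma$ whose grandparent is a non-hub that has been mapped to class $b$. By (P2), each step lands in class $b$ with conditional probability $O(d^{-8c})$. So the conditional means of the increments of $n_b$ sum to $O(d^{-7c}D)$. Apply~\eqref{tail} with $u=d^{-c/3}D$. Except with negligible probability, $n_b=o(D)$ for all $b$.

For $z\in U_\sigma$, let $m_z$ count the vertices of $\sigma$ whose parent has been mapped into $N_{J_g}(z)$. This bounds the number of steps that expose $z$. Consider the step for such a parent $w$. By~\eqref{codeg} and (P2), it lands in $N_{J_g}(z)$ with conditional probability at most $(1+o(1))\rho pf_g$, unless the parent of $w$ was mapped to the class of $z$. In the exceptional case the parent of $w$ is not a hub, since $\cl(z)\ne\beta$. So the conditional means of the increments of $m_z$ sum to at most
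\[
(1+o(1))\rho pf_gt_\sigma+n_{\cl(z)}\le(1-2\gamma+o(1))D.
\]
By~\eqref{tail} with $u=d^{-c/3}D$, we have $m_z\le(1-2\gamma+o(1))D$ except with negligible probability.

Now let $\sigma$ be any type. By (P1), the steps that expose $z$ have conditional mean length at most $(1+o(1))/D$. Also by (P1), except with negligible probability no step lasts longer than $d^{-1/2}$. Applying~\eqref{tail} to the lengths truncated at $d^{-1/2}$, with $u=d^{-1/5}$, gives $e_z\le1-2\gamma+o(1)$ except with negligible probability.

It remains to justify the union bound over $z$. Both $m_z$ and $e_z$ are zero until some vertex is mapped within distance two of $z$. We apply the above estimates conditionally on the history up to that moment. In any attempt, only $O(d^3)$ vertices $z$ have such a moment. Hence (A5) applies with negligible probability.
\end{proof}

Let $v$ have parent $u$. Let $w_\beta(v;x,y)$ be the sum, over all starts of class $\beta$, of the probability that the attempt gets as far as mapping $v$, and has $\varphi(u)=x$ and $\varphi(v)=y$. The attempt may be aborted afterwards, and $y$ may be bad.

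\begin{claim}\label{marginal}
We have $w_\beta(v;x,y)\le(1+o(1))p/(Q\omega_uD_v)$. If $y$ is good, then also $\sum_xw_\beta(v;x,y)\le(1+o(1))p/(Q\omega_v)$.
\end{claim}

\begin{proof}
Let $T'$ be the subtree of the vertices up to $v$ in our order. Consider the process that embeds $T'$ with no abort rule other than (A5). By Lemma~\ref{density}, an outcome without overflow, consisting of the map $\varphi$ and the lengths of the steps, has density
\[
\prod_k\frac1{|C_k(\varphi(\text{parent of }k))|}\ \prod_{z\in U\setminus\varphi(T')}(1-e_z),
\]
where $k$ ranges over the non-root hubs of $T'$. Neither this density nor the set of outcomes without overflow depends on the order in which $T'$ is embedded. So we may embed the path from the root to $v$ first. It therefore suffices to prove the bounds for the process that embeds only this path. We count only outcomes without overflow in which all proper ancestors of $v$ have good images.

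Cut the path into \emph{stretches}. Each hub and each spoke is a stretch by itself, and the vertices from one group form a stretch. There are at most $3h+1$ stretches, and only the last can lie in the bulk. Distinct stretches use disjoint sets of clocks. So a stretch depends on the earlier ones only through the image of the vertex just before it.

Let $u_1,\dots,u_\ell$ be a stretch, preceded by $u_0$. Suppose that each good vertex is the image of $u_0$ with total weight at most $\kappa p/(Q\omega_{u_0})$. For the root this holds with $\kappa=1$. We show that each pair $(x,y)$ is the image of $(u_{\ell-1},u_\ell)$ with weight at most
\begin{equation}\label{stretch}
(1+O(\eta))\frac{\kappa p}{Q\,\omega_{u_{\ell-1}}D_{u_\ell}}.
\end{equation}
Here and below, $O(\eta)$ is replaced by $o(1)$ for a stretch in the bulk.

If $\ell=1$, then by symmetry each candidate is chosen with probability at most $1/|C_{u_1}(x)|$, and~\eqref{stretch} follows from~\eqref{deg}. If $\ell\ge2$, the stretch lies in a group $g$. Apply Lemma~\ref{reverse} to $J_g$ and $W=U_{u_1}\cup U_{u_2}$, where $S$ and $A$ are the sets of good vertices in $U_{u_0}$ and $U_{u_1}$. By~\eqref{deg}, we may take $D_i=(1+O(\eta))pf_gd'\omega_{u_i}$ for $i=0,1,2$. The weight of $(x,y)$ is then at most
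\[
(1+O(\eta))\frac{\kappa p}{Q\,pf_gd'\,\omega_{u_1}\omega_{u_2}}.
\]
This is~\eqref{stretch}, since the two types of $g$ alternate along the stretch.

Now let $y$ be good. Sum~\eqref{stretch} over $x$, using the second part of~\eqref{deg}. We find that $y$ is the image of $u_\ell$ with weight at most $(1+O(\eta))\kappa p/(Q\omega_{u_\ell})$. Since $(1+O(\eta))^{3h+1}=1+o(1)$, the claim follows by induction.
\end{proof}

For an embedding $\varphi$, let $\mu(\varphi)$ be $(1-\gamma)\rho$ times the sum, over all starts, of the probability that the attempt succeeds with result $\varphi$. We say that $\varphi$ \emph{takes} its pool edges and the homes $(k,\varphi(k))$. All of these lie in $R$. The \emph{load} of a set of resources is the total $\mu$-weight of the embeddings that take all of them.

\begin{claim}\label{load}
Every resource has load at most $1$. Every pair of pool edges with a common vertex has load at most $\vartheta$, where $\vartheta=O(d^{-c})$.
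\end{claim}

\begin{proof}
A home $(k,y)$ can only be taken if $\beta=\cl(y)$ and $y$ is good. By Claim~\ref{marginal}, its load is at most $(1-\gamma)\rho(1+o(1))\le1$.

Let $xy$ be an edge in the pool of $g$, and let $v\in g$ have parent $u$. The sides determine which end of $xy$ can be the image of $v$; say it is $y$. By (C), there are $(1\pm\eta)Q\omega_u\omega_v$ classes $\beta$ with $x\in U_u$ and $y\in U_v$. So Claim~\ref{marginal} gives
\[
\sum_\beta w_\beta(v;x,y)\le\frac{1+o(1)}{f_gd'}.
\]
Since $\rho|g|\le f_gd'$, summing over $v\in g$ shows that the load of $xy$ is at most $1$. This bound remains true if we also count attempts that use $xy$ and are aborted later.

Suppose that an attempt uses two pool edges at a vertex $w$. Once it has used the first, the second can only arise in the step for an ordinary child of the non-hub mapped to $w$. There are at most $d^{1-c}$ such children in the bulk and at most one in a path group. By (P3), the second edge is used with conditional probability $O(d^{-c})$.
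\end{proof}

\subsection{Removing the copies}

Choose $0<q\le1/d$ so small that $1/q$ exceeds $|V_0|$ plus the number of resources. Put $p_i=(1-q)^i$, and let $R_0$ be the set of all resources. As long as $p_i\ge\gamma$, let $\mu_i$ be the measure $\mu$ defined by $R=R_i$ and $p=p_i$. We obtain $R_{i+1}$ by performing at most one of the following actions.
\begin{itemize}
\item With probability $q\mu_i(\varphi)$, add $\varphi$ to our packing and delete the resources it takes.
\item With probability $q(1-\text{load of }e)$, delete only the resource $e\in R_i$.
\end{itemize}
By Claim~\ref{load} and the choice of $q$, these are valid probabilities. Every resource of $R_i$ is deleted with probability exactly $q$, whether or not there are bad vertices. The process has $O(1/q)$ rounds.

No home is taken twice, so each hub has distinct images in distinct copies. Let us check that the copies are edge-disjoint. No pool edge is taken twice. Any other edge of a copy is a $k$-link, or a plain edge between two classes whose colour is the spoke type of $k$, for some hub $k$. The edge determines $k$, and its end on the side of $k$ is the image of $k$. So it lies in only one copy.

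\begin{claim}\label{fewbad}
For each $i$ and each vertex $x$, the probability that $x$ is bad with respect to $R_i$ and $p_i$ is negligible.
\end{claim}

\begin{proof}
Fix a test $\mathcal F$ at $x$, and let $Z_i$ be the number of its members contained in $R_i$. If the members are singletons, then $Z_i/p_i$ is a martingale. If they are pairs, then by Claim~\ref{load} each surviving pair is destroyed with probability between $(2-\vartheta)q$ and $2q$. In this case $Z_i/(1-(2-\vartheta)q)^i$ is a supermartingale, and its denominator is $(1+O(d^{-c}))p_i^2$.

One action destroys at most $L$ members, where $L=2$ for a fine test, and $L=2M+4$ for a coarse test by (A4). The expected number destroyed in one round is $O(qd/Q)$. So the martingale part of our sequence has differences $O(L)$, and its conditional variances sum to $O(Ld/Q)$.

Apply Freedman's inequality with $u=d^{2/3}$ for a fine test, and with $u=d^{1-c/5}/(2Q)$ for a coarse test. The exponents are $\Omega(d^{1/3})$ and $\Omega(d^{c/10})$, respectively. So each of the at most $d^3$ tests at $x$ fails with negligible probability.
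\end{proof}

We can now count the copies. Since $H$ is nearly regular, $|V(H)|\le3|V_0|$. Each home lies in $R_i$ with probability $p_i$. So by Claim~\ref{fewbad}, the expected number of starts in round $i$ is at least $(p_i-o(1))|V_0|$.

By the first bound of Claim~\ref{marginal}, the probabilities of an abort by (A1) sum, over all starts, to at most $d^{O(1)}$ times the number of bad vertices. In expectation this is $o(|V_0|)$. Together with Claim~\ref{success}, this shows that the expected total weight of $\mu_i$ is at least $(1-\gamma-o(1))\rho p_i|V_0|$.

Finally, $\sum_iqp_i\ge1-\gamma$, where the sum is over all rounds. So the expected number of copies in the packing is at least
\[
(1-\gamma-o(1))(1-\gamma)\rho|V_0|\ge(1-\eps)\rho|V_0|.
\]
Some outcome attains this bound, which proves Lemma~\ref{pack}.\qed

\section{Sharpness and open cases}\label{sec:limits}

The degree bound in Theorem~\ref{light} is asymptotically optimal, since $K_t$ is $(t-1)$-regular and contains no tree with $t$ edges. For Theorem~\ref{main}(a), the obstruction comes from stars.

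\begin{proposition}\label{stars}
If $d/2<t\le d$, then $K_{d+1}$ contains at most $2(d-t)+1$ edge-disjoint stars with $t$ edges.
\end{proposition}

\begin{proof}
Suppose there are $m\ge1$ such stars. Their centres are distinct because $2t>d$, and each of their edges meets a centre. So $mt\le\binom m2+m(d+1-m)$, which rearranges to the stated bound.
\end{proof}

Thus for $t=(1/2+\alpha)d$, the stars cover at most a $1-4\alpha^2+o(1)$ fraction of the edges. So the degree $2t$ in Theorem~\ref{main}(a) cannot be replaced by $(2-\alpha)t$ if we wish to cover almost all edges, and Theorem~\ref{light} needs some bound on the maximum degree.

The exact form of Conjecture~\ref{GH} remains open. Our argument leaves a small fraction of the edges uncovered, and in the bipartite case it needs degree slightly above $t$.

There is also a natural question in the $r$-partite setting of~\cite{Stein}. Suppose that every $(r-1)$-set in the shadow of an $r$-partite $r$-graph lies in exactly $d$ edges, where $d$ is large. Can all but an $\eps$ fraction of the edges be decomposed into copies of any given tight $r$-tree with $\lfloor(1-\eps/2)d\rfloor$ edges? Theorem~\ref{main}(b) gives a positive answer for $r=2$.

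\begin{thebibliography}{99}

\bibitem{AB} T.~Adamczewski and T.~F.~Bloom. FrontierMath Erd\H os. arXiv:2609.25050.

\bibitem{ABCHPT} P.~Allen, J.~B\"ottcher, D.~Clemens, J.~Hladk\'y, D.~Piguet and A.~Taraz. The tree packing conjecture for trees of almost linear maximum degree. arXiv:2106.11720.

\bibitem{CKKO} P.~Condon, J.~Kim, D.~K\"uhn and D.~Osthus. A bandwidth theorem for approximate decompositions. \emph{Proc. London Math. Soc.} 118 (2019).

\bibitem{FNSS} C.~G.~Fernandes, T.~Naia, G.~Santos and M.~Stein. Packing large balanced trees into bipartite graphs. arXiv:2410.13290.

\bibitem{Fre} B.~Frederickson. Erd\H os--S\'os via random cyclic orderings. arXiv:2609.21159.

\bibitem{Freed} D.~A.~Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem{Gal} F.~Galvin. The list chromatic index of a bipartite multigraph. \emph{J. Combin. Theory Ser. B} 63 (1995), 153--158.

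\bibitem{Hag} R.~H\"aggkvist. Decompositions of complete bipartite graphs. In \emph{Surveys in Combinatorics, 1989}, Cambridge University Press, 115--147.

\bibitem{KS} P.~Keevash and K.~Staden. Ringel's tree packing conjecture in quasirandom graphs. arXiv:2004.09947.

\bibitem{MR} M.~Molloy and B.~Reed. \emph{Graph Colouring and the Probabilistic Method}. Springer, 2002.

\bibitem{MMPS} R.~Montgomery, A.~M\"uyesser, A.~Pokrovskiy and B.~Sudakov. Approximate path decompositions of regular graphs. \emph{J. London Math. Soc.} (2025).

\bibitem{MPS} R.~Montgomery, A.~Pokrovskiy and B.~Sudakov. A proof of Ringel's conjecture. \emph{Geom. Funct. Anal.} 31 (2021), 663--720.

\bibitem{MV} D.~Mubayi and J.~Verstra\"ete. Kalai's conjecture for tight trees. arXiv:2609.08012.

\bibitem{PT} S.~Popov and A.~Teixeira. Soft local times and decoupling of random interlacements. \emph{J. Eur. Math. Soc.} 17 (2015), 2545--2593.

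\bibitem{RS} O.~Riordan and A.~Scott. A short proof of the Erd\H os--S\'os conjecture. arXiv:2609.15893.

\bibitem{Stein} M.~Stein. Kalai's conjecture in $r$-partite $r$-graphs. arXiv preprint, 2019.

\end{thebibliography}

\end{document}
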